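\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
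\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title[Number fields ramified at a single prime]{Number fields ramified at a single prime and covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Fix a non-empty finite set $S$ of primes. Let $\Q_S$ be the union of the number fields unramified outside $S$ and $\infty$, and let $G_S$ be its Galois group over $\Q$. For $p\in S$, a place of $\Q_S$ above $p$ gives a homomorphism
\begin{equation}\label{dec}
\Gal(\Qb_p/\Q_p)\longrightarrow G_S .
\end{equation}
Greenberg asked whether it is injective. Equivalently, is every finite extension of $\Q_p$ a completion of a number field unramified outside $S$? This strengthens a question of Milne, who asked whether every integer divides the order of $G_S$.

Chenevier \cite{Ch} proved injectivity when $S$ contains a second prime satisfying suitable congruences. Chenevier and Clozel \cite{CC} proved it whenever $|S|\geq 2$. Both papers use $\ell$-adic representations attached to automorphic forms, with $\ell\in S\setminus\{p\}$, and control them at $p$ by the local Langlands correspondence. When $S=\{p\}$ only $p$-adic representations are available, and the local component at $p$ of an automorphic representation does not determine the kernel of the local Galois representation. This case is left as a tentative conjecture at the end of \cite{CC}; see also \cite[\S4.2]{Ch}. Large extensions ramified only at $p$ have been constructed in other ways, for instance in \cite{AI}, \cite{Dem} and \cite{Gr}. Each of these has a virtually pro-$p$ Galois group, so it sees only a finite quotient of tame inertia.

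Our main result is the following (Theorem \ref{main}).

\medskip
\noindent\textbf{Theorem A.} \emph{For every sufficiently large prime $p$, the map \eqref{dec} is injective for $S=\{p\}$.}
\medskip

Together with \cite{CC}, this answers Greenberg's question for all but finitely many sets $S$.

The proof is geometric. Let $X=\PP^1\setminus\{0,1,\infty\}$, with coordinate $t$. An \emph{interior disc} is a closed disc of radius $<1$ contained in the region $|t|=|t-1|=1$ of $X_{\C_p}$. We first reduce the problem to the existence of one cover of $X$.

\medskip
\noindent\textbf{Theorem B.} \emph{Let $p$ be odd. Suppose that $X$ has a finite \'etale cover $Y$ over $\Z[1/p,\mu_p]$, Galois over $\Qb$, whose monodromy group over some interior disc is not a $p$-group. Then \eqref{dec} is injective for $S=\{p\}$.}
\medskip

This is proved in Chapter 1. From $Y$ we obtain a cover whose Berkovich space has a loop above a small disc $D$. We pull it back by $n$ cross-ratios to an $n$-dimensional space of configurations of points on $\PP^1$. Each solution of the system ``all $n$ cross-ratios lie in $D$'' then carries an $n$-dimensional topological cycle. By a theorem of Berkovich these cycles are visible in $p$-adic \'etale cohomology, which is unramified outside $p$. So the kernel of \eqref{dec} cannot move the solutions. Finally, von Staudt's constructions, used as in Mn\"ev's universality theorem \cite{Mn}, express any polynomial equation by such a system.

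A cover of $X$ has good reduction at the primes not dividing the order of its Galois group \cite[XIII]{SGA1}. This only yields $p$-group covers, which never satisfy the hypothesis of Theorem B. The $p$-torsion of the Legendre family has the required monodromy on supersingular discs, but it has bad reduction at $2$. We replace the Legendre family by a local system $W$ of weight $14$, obtained by integrating the tenth symmetric power of $H^1$ over a space of binary quartics.

\medskip
\noindent\textbf{Theorem C.} \emph{The local system $W$ on $X$ defined in \S\ref{defW} has infinite monodromy. For all primes $q\neq\ell$, its $\ell$-adic realisation has good reduction at $q$.}
\medskip

This is the subject of Chapter 2. Only $q=2$ is in question, and we treat it with no geometry in characteristic $2$. Following the use of Brauer characters by Deligne and Illusie \cite{Il}, we compute the wild ramification at $2$ after reducing the coefficients modulo $3$. It equals that of three copies of the symmetric square of the Legendre family. We then find three such copies in the cohomology of the boundary, two of which come from the cusp form of weight $12$. No ramification is left for $W$.

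\medskip
\noindent\textbf{Theorem D.} \emph{For every sufficiently large $p$, the cover of $X_{\Qb}$ which trivialises the reduction modulo $p$ of a stable lattice in $W_p$ has, over some interior disc, a monodromy group which is not a $p$-group.}
\medskip

Chapter 3 proves this by showing that a Hasse invariant is non-zero and has a zero of small order. The order is bounded by means of the differential equation, as in Igusa's proof that the supersingular polynomial has simple roots \cite{Ig}. The short Chapter 4 deduces Theorem A.

The result falls short of the full conjecture. Finitely many primes are excluded in Chapter 3, and we have not computed a bound for them.

\section{A criterion for injectivity}

\subsection{Conventions}\label{conv}
In this chapter $p$ is odd. Fix an embedding $\Qb\subset\C_p$ and normalise the valuation by $v(p)=1$. Let $H$ be the kernel of \eqref{dec} for $S=\{p\}$. It fixes $\mu_{p^\infty}$. A \emph{good cover} is a finite \'etale cover of $X$ over $\Z[1/p,\zeta]$, for some $\zeta\in\mu_{p^\infty}$.

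Analytic spaces are Berkovich spaces over $\C_p$, radii of discs lie in $|\C_p^\times|$, and $|Z|$ is the topological space underlying $Z$. We recall some standard facts on curves \cite[Ch.~4]{Be1}. A smooth affinoid curve retracts onto a finite graph, which may be chosen stable under a given finite group of automorphisms. The branches at a point of type $2$ correspond to the closed points of its residual curve. In a Galois cover, the stabiliser of such a point acts on the residual curve with kernel a $p$-group. The stabiliser of a branch is the inverse image of the inertia group of the corresponding closed point. In particular it is an extension of a cyclic group of order prime to $p$ by a $p$-group. The monodromy group of a Galois cover over a disc is the stabiliser of a connected component of the inverse image of the disc.

We shall use the following consequence of Abhyankar's lemma \cite[4.7.1]{Ka}.

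\begin{itemize}
\item[(L)] Let $T$ be smooth over $\cO_F[1/N]$, where $F$ is a number field, and let $\ell\mid N$. Let $\pi:B\to T$ be the complement of a relative normal crossings divisor in a smooth proper $T$-scheme. Then $R^i\pi_!$ takes lisse $\ell$-adic sheaves to lisse sheaves.
\end{itemize}

For the rest of the chapter we assume the hypothesis of Theorem B.

\subsection{A loop above a disc}

\begin{lemma}\label{loop}
There are a good cover $Y'$ and an interior disc $D$ whose inverse image $Z$ in $Y'$ satisfies $H^1(|Z|,\Q)\neq0$.
\end{lemma}

\begin{proof}
Let $D_0$ be an interior disc over which the monodromy group of $Y$ is not a $p$-group. Choose $\zeta$ of order $p^k$ such that $|\zeta-1|$ exceeds the radius of $D_0$. Then $D_1=\zeta^{-1}D_0$ is disjoint from $D_0$, and both lie in an interior disc $D_2$. Let $Y'$ be the fibre product, over $\mathbb G_m\setminus\mu_{p^k}$, of $Y$ and its pull-back by $t\mapsto\zeta t$. Let $Z_2$ be a connected component of $Y'$ above $D_2$. It is a Galois cover of $D_2$, and its monodromy groups over $D_0$ and $D_1$ are not $p$-groups.

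Suppose that $|Z_2|$ contains no loop. Then the Galois group acts on a finite tree, so it fixes a point $y$. This is the only point above its image $\xi\in D_2$. By symmetry we may assume $\xi\notin D_0$. Let $Z_0$ be a component of $Z_2$ above $D_0$, and let $b$ be the outgoing branch at the boundary point of $D_0$. Every branch above $b$ issuing from $Z_0$ extends to a lift of the segment joining $D_0$ to $\xi$, and this lift ends at $y$. Two distinct such branches would therefore lie on a loop. So there is only one, and $\Gal(Z_0/D_0)$ is its stabiliser. A closed disc has no non-trivial connected cyclic \'etale cover of degree prime to $p$. Hence $\Gal(Z_0/D_0)$ is a $p$-group, a contradiction.

Now view $Y'$ as a good cover of $X$ through $t\mapsto t^{p^k}$, and take for $D$ an interior disc containing the image of $D_2$.
\end{proof}

We may enlarge $D$. So we write $D=\{v(t-z)\geq\delta\}$, where $0<\delta\leq1$ and $z$ is the Teichm\"uller lift of some $\bar z\in\Fb_p\setminus\{0,1\}$.

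\subsection{Systems of cross-ratios}
For distinct points $a,b,c$ of a projective line, let $[a,b,c;y]$ be the image of $y$ under the homography sending $(0,1,\infty)$ to $(a,b,c)$. We call $y$ the cross-ratio of these four points.

Let $N\geq5$, $n=N-4$, and $\zeta\in\mu_{p^\infty}\setminus\{1\}$. Let $B$ be the scheme over $\Z[1/p,\zeta]$ of $N$-tuples of distinct points
\[
(a_1,\dots,a_N)=(0,1,\infty,a_4,\dots,a_{N-1},\zeta).
\]
It has relative dimension $n$. It is the fibre of $M_{0,N}\to M_{0,4}=X$ at the integral point $\zeta$, so $\overline M_{0,N}$ provides a compactification as in (L). Let $f:B\to X^n$ be a morphism whose components are cross-ratios of four of the $a_i$. The group $H$ acts on $|B^{\rm an}|$.

\begin{prop}\label{rigid}
Let $s:D^n\to B^{\rm an}$ be a section of $f$. For every $h\in H$, the sets $s(D^n)$ and $h(s(D^n))$ meet.
\end{prop}

\begin{proof}
Put $B'=B\times_{X^n}Y'^{\,n}$, a finite \'etale cover of $B$ after enlarging the cyclotomic base ring. By (L), the representation $H^n_c(B'_{\Qb},\Q_p)$ is unramified outside $p$, so $H$ acts trivially on it. For a separated scheme of finite type over a finite extension of $\Q_p$, Berkovich \cite[Theorem 1.1]{Be3} proved that the natural Galois-equivariant map
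\[
H^n_c(|B'^{\,\rm an}|,\Q_p)\longrightarrow H^n_c(B'_{\Qb_p},\Q_p)
\]
is injective. So $H$ acts trivially on the source.

The inverse image $K$ of $s(D^n)$ in $|B'^{\,\rm an}|$ is compact and homeomorphic to $|Z^n|$. The $n$-th power of a semistable model of $Z$ is polystable. So $|Z^n|$ retracts onto the $n$-th power of the skeleton of $Z$ \cite[\S5]{Be2}, and $H^n(K,\Q_p)\neq0$.

Suppose that $K\cap hK=\emptyset$. The space $|B'^{\,\rm an}|$ has dimension at most $n$ \cite[Theorem 3.2.6]{Be1}. Hence the restriction
\[
H^n_c(|B'^{\,\rm an}|,\Q_p)\longrightarrow H^n(K,\Q_p)\oplus H^n(hK,\Q_p)
\]
is surjective. A class which is non-zero on $K$ and zero on $hK$ is not fixed by $h$, a contradiction.
\end{proof}

The next lemma shows that one value of the cross-ratio suffices for von Staudt's constructions.

\begin{lemma}\label{staudt}
Let $\kappa$ be a field containing $\bar z$. Let $E\subset\PP^1(\kappa)$ contain $0,1,\infty$, and suppose that $[a,b,c;\bar z]\in E$ for all distinct $a,b,c\in E$. Then $E^\circ=E\setminus\{\infty\}$ is a subfield of $\kappa$.
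\end{lemma}

\begin{proof}
The set $E^\circ$ is stable under $c\mapsto[c,0,\infty;\bar z]=(1-\bar z)c$, and under
\[
m_a:c\longmapsto[a,c,\infty;\bar z]=a+\bar z(c-a)\qquad(a\in E^\circ).
\]
These maps have finite order, so they permute $E^\circ$. As $m_am_0^{-1}$ is translation by $(1-\bar z)a$, the set $E^\circ$ is an additive group. The same applies to the image of $E$ under $c\mapsto1/c$, which satisfies the same hypotheses. Thus $E$ is stable under $c\mapsto c+1$ and $c\mapsto c/(c+1)$, hence under $c\mapsto-1/c$. Hua's identity $1/c-1/(c+1)=1/(c^2+c)$ shows that $E^\circ$ is stable under squaring. Since $p$ is odd, it is stable under products.
\end{proof}

\subsection{Proof of Theorem B}
Let $\C_p^\flat$ be the tilt of $\C_p$. The map $x\mapsto x^\sharp$ induces a Galois-equivariant ring isomorphism
\begin{equation}\label{tilt}
\cO_{\C_p^\flat}/\{v\geq\delta\}\simeq\cO_{\C_p}/\{v\geq\delta\}.
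\end{equation}
Put $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and $\mathbb E=\F_p((\varepsilon-1))\subset\C_p^\flat$. By the theory of the field of norms \cite{Wi}, the action on $\C_p^\flat$ identifies $\Gal(\Qb_p/\Q_p(\mu_{p^\infty}))$ with $\Gal(\mathbb E^{\rm sep}/\mathbb E)$. It is therefore enough to show that each $h\in H$ fixes each finite separable extension $\mathbb E'\neq\mathbb E$ of $\mathbb E$.

\emph{Step 1: an equation for $\mathbb E'$.} The elements $x_0$ such that $\F_p[x_0]$ is dense in $\cO_{\mathbb E'}$ form a non-empty open set. Choose one. By separability $d\varepsilon/dx_0\neq0$. Choose $R\in\F_p[T]$ with $R(x_0)$ very close to $\varepsilon$. Then $R'(x_0)$ is close to $d\varepsilon/dx_0$. Newton's method gives $x$ near $x_0$ such that
\[
R(x)=\varepsilon,\qquad R'(x)\neq0,\qquad \F_p[x]\text{ is dense in }\cO_{\mathbb E'}.
\]
The polynomial $R$ is non-constant and different from $T$. We must show that $hx=x$.

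\emph{Step 2: a construction of $R$.} Let $\F_r=\F_p(\bar z)$. By Lemma \ref{staudt} there is a sequence of distinct points of $\PP^1(\F_r(T))$,
\[
P_1=0,\quad P_2=1,\quad P_3=\infty,\quad P_4=T,\quad P_5,\ \dots,\ P_N=R,
\]
in which each $P_i$ with $i\geq5$ equals $[P_{i_1},P_{i_2},P_{i_3};\bar z]$ for three earlier indices. For this $N$, let $f=(f_5,\dots,f_N)$, where $f_i$ is the cross-ratio of $a_{i_1},a_{i_2},a_{i_3},a_i$.

Take indeterminates $y=(y_5,\dots,y_N)$. Define $\mathbf P_i=P_i$ for $i\leq4$, and $\mathbf P_i=[\mathbf P_{i_1},\mathbf P_{i_2},\mathbf P_{i_3};y_i]$ for $i\geq5$. Write $Q\mapsto\overline Q$ for the map $\Z[T,y]\to\F_r[T]$ sending each $y_i$ to $\bar z$. By induction, the $\mathbf P_i$ with $i\neq3$ lie in the localisation of $\Z[T,y]$ at the kernel of this map, and they reduce to the $P_i$. Their differences are units there. So there is $Q\in\Z[T,y]$ with $\overline Q\neq0$ such that these $\mathbf P_i$ and the inverses of their differences lie in $\Z[T,y,1/Q]$. We may assume that $G=Q\,\mathbf P_N$ is a polynomial. Then $\overline G=\overline QR$.

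\emph{Step 3: a section of $f$.} For $j\geq1$ put
\[
\xi=(x^{1/r^j})^\sharp,\qquad \zeta=(\varepsilon^{1/r^j})^\sharp,\qquad \gamma=r^{-j}\,v\big(\overline Q(x)R'(x)\big).
\]
Here $\zeta$ is a root of unity of order $r^j$, and $\gamma$ is finite because $x$ is transcendental over $\F_p$. Take $j$ so large that $2\gamma<\delta$, and define $B$ with this $\zeta$.

Regard $F=G-\zeta Q$ as a polynomial in $T$ over the ring of power-bounded functions on $D^n$. Modulo $\{v\geq\delta\}$ we have $y_i\equiv z$. So \eqref{tilt} shows that, at every point of $D^n$,
\[
v(F(\xi,y))\geq\delta,\qquad v(\partial_TF(\xi,y))=\gamma,\qquad v(Q(\xi,y))\leq\gamma .
\]
Newton's method gives an analytic function $T(y)$ on $D^n$ with $F(T(y),y)=0$ and $v(T(y)-\xi)\geq\delta-\gamma$. As $\delta-\gamma>\gamma$, the function $Q(T(y),y)$ is invertible. The points $a_i=\mathbf P_i(T(y),y)$ are therefore distinct, and $a_N=\zeta$. They define a section $s:D^n\to B^{\rm an}$ of $f$.

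\emph{Step 4: conclusion.} We have $v(a_4-\xi)\geq\delta-\gamma$ on $s(D^n)$, and $v(a_4-h\xi)\geq\delta-\gamma$ on $h(s(D^n))$. By Proposition \ref{rigid}, $v(h\xi-\xi)\geq\delta-\gamma$. By \eqref{tilt},
\[
v(hx-x)\geq r^j(\delta-\gamma)\geq r^j\delta/2 .
\]
Letting $j$ tend to infinity gives $hx=x$. \qed

\section{A local system with good reduction everywhere}

\subsection{Definition}\label{defW}
Let $q\neq\ell$ be primes. An $\ell$-adic representation of $\pi_1(X_{\Qb})$ has \emph{good reduction at $q$} if, for every embedding $\Qb\to\Qb_q$, it factors through the specialisation map to the tame fundamental group of $X_{\Fb_q}$.

For $t\in X$ let $A$ be the divisor $(0)+(1)+(t)+(\infty)$ on $\PP^1$. Identify $\PP^4$ with the space of effective divisors $F$ of degree $4$. Put $\cV_t=\Sym^4(\PP^1\setminus A)$. It is the complement of four hyperplanes in $\PP^4$, hence affine. Let $\cU_t\subset\cV_t$ be the set of reduced divisors. These are the fibres of families $\cU\subset\cV$ over $X$. We write $\pi$ for any projection to $X$.

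A point of $\cV_t$ is the divisor of a monic quartic $f$. Let $\cL$ be the rank one local system on $\cV$ defined by $\sqrt{f(0)f(1)f(t)}$, that is, by the square root of the resultant of $A$ and $F$. For $F$ reduced, let $E_f$ be the smooth projective curve $y^2=f(x)$. For $k$ even, put $\cH_k=\Sym^kH^1(E_f)$. This is unchanged when $f$ is scaled. So it is a $\mathrm{PGL}_2$-equivariant local system on the set of all reduced divisors in $\PP^4$. We define
\[
W=\mathrm{image}\big(R^4\pi_!(\cH_{10}\otimes\cL)\longrightarrow R^4\pi_*(\cH_{10}\otimes\cL)\big),\qquad \pi:\cU\to X .
\]
This is a $\Q$-local system on $X(\C)$. The same formula defines $\ell$-adic sheaves $W_\ell$ on $X_\Q$.

The family $\cU\to X$ is the quotient of $M_{0,8}\to M_{0,4}$ by a free action of $\mathfrak S_4$. By (L), $W_\ell$ is lisse on $X$ over $\Z[1/2\ell]$. So it has good reduction at every odd $q\neq\ell$.

\subsection{Four character sums}
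We work in the Grothendieck group of $\Q$-local systems on $X(\C)$, and write $\equiv$ for equality modulo multiples of the trivial one. Let $V_k$ be the class of $R\pi_!(\cH_k\otimes\cL)$. Let $\Lambda$ be the class of $\Sym^2H^1$ of the Legendre family. Consider the following strata of $\cV$:
\[
\cS_1=\{2d+G:\ G\text{ reduced of degree }2,\ d\notin G\},\qquad \cS_2=\{3d+e:\ d\neq e\}.
\]

\begin{lemma}\label{sums}
We have $V_0\equiv0$, $V_2\equiv\Lambda$, $[R\pi_!(\cL|_{\cS_1})]\equiv-\Lambda$ and $[R\pi_!(\cL|_{\cS_2})]\equiv\Lambda$.
\end{lemma}

\begin{proof}
By (L), these classes come from virtual lisse sheaves on $X$ over $\Z[1/2\ell]$. By specialisation and Chebotarev's theorem, it suffices to compare traces of Frobenius at $t\in X(\F_r)$, $r$ odd, up to terms depending only on $r$. We write $\sim$ for this relation.

Let $\chi$ be the quadratic character of $\F_r$. For effective divisors $D,E$ of even degree, put $\langle D,E\rangle=\chi(\mathrm{Res}(D,E))$. The trace of $\cL$ at $F$ is $\langle A,F\rangle$. Suppose that $D$ is supported on $n(D)$ rational points and is not twice a divisor. For $j$ even,
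\[
c_j(D)=\sum_{\deg E=j}\langle D,E\rangle
\]
is the coefficient of $u^j$ in the $L$-function of a quadratic character on $\PP^1\setminus D$. This $L$-function is a polynomial of degree $n(D)-2$. For $D=A$ it is $1-\alpha u+ru^2$, and the trace of $\Lambda$ is $\alpha^2-r$. So $c_2(A)=r$ and $c_4(A)=0$. Inverting the $L$-function, with $\mu$ the M\"obius function, we get
\[
\sum_{\deg G=2}\mu(G)\langle A,G\rangle=\alpha^2-r .
\]

The sum of the traces of $\cL$ over $\cS_2$ is $\alpha^2-(r-3)$. A reduced $G$ of degree $2$ has $1+\mu(G)$ rational points, so the sum over $\cS_1$ is
\[
\Sigma_1=\sum_{G\text{ reduced}}\langle A,G\rangle\,(r-4-\mu(G))\sim-(\alpha^2-r).
\]
This proves the last two assertions. Sieving out square factors gives
\begin{equation}\label{sieve}
\sum_{F\text{ reduced}}\langle D,F\rangle=c_4(D)-(r+1-n(D))\,c_2(D)+m,
\end{equation}
where $m$ depends only on $r$ and $n(D)$. Taking $D=A$ shows that $V_0\equiv0$.

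The trace of $\cH_2$ at $F$ is $\sum_{x,x'}\langle x+x',F\rangle-r$, where $x,x'$ run over $\PP^1(\F_r)$. So we sum \eqref{sieve} over $D=A+x+x'$. Here $c_4(D)=r^2$ if $n(D)=6$, and $c_4(D)=0$ otherwise. Only the middle term of \eqref{sieve} matters. If $g$ is a quadratic form defining $G$, its sum is
\[
-\sum_{\deg G=2}\langle A,G\rangle\sum_{d\notin A}\Big(\sum_{x\neq d}\chi(g(x))\Big)^2 .
\]
The non-reduced $G$ contribute a function of $r$. For reduced $G$ the sum of $\chi(g(x))$ over all of $\PP^1(\F_r)$ is zero, so the inner square is $\chi(g(d))^2$. The total is therefore $\sim-\Sigma_1$, and $V_2\equiv\Lambda$.
\end{proof}

\subsection{The intermediate extension}
Let $P$ be the intermediate extension of $\cH_{10}$ to $\PP^4$, normalised so that $P[4]$ is perverse \cite{BBD}. It is $\mathrm{PGL}_2$-equivariant. Put
\[
K=R\pi_!(P\otimes\cL),\qquad\pi:\cV\to X .
\]
The map from compactly supported to ordinary cohomology of $\cU_t$ factors through $H^4_c(\cV_t,P\otimes\cL)$. So $W$ is a subquotient of $H^4(K)$.

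\begin{prop}\label{IC}
We have $[H^4(K)]\equiv V_{10}-3\Lambda$.
\end{prop}

\begin{proof}
We first compute $[K]$, one stratum at a time. The open stratum $\cU$ gives $V_{10}$.

On $\cS_1$, the complex $P$ is the sheaf of invariants of a transvection. It is spanned by the tenth power of the vanishing cycle, so it is trivial of rank one. By Lemma \ref{sums}, $\cS_1$ gives $-\Lambda$.

The divisors $3d+e$ form a $\mathrm{PGL}_2$-orbit with connected stabiliser, so the cohomology sheaves of $P$ are constant on $\cS_2$. A transversal slice is the plane of the curves $y^2=x^3+ax+b$. Its link is a circle bundle over the compactified modular orbifold. By the Gysin sequence, the stalk of $P$ is concentrated in degree $1$, where it equals the parabolic cohomology $H^1_{\rm par}(\mathrm{SL}_2(\Z),\Sym^{10})$. This has dimension $2$ by the Eichler--Shimura isomorphism. So $\cS_2$ gives $-2\Lambda$.

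On the strata $\{2d+2e\}$ and $\{4d\}$, the system $\cL$ is trivial, and the cohomology sheaves of $P$ become constant when the points are ordered. The cohomology of the ordered configuration spaces of $\PP^1\setminus A$ has only trivial constituents. Hence $[K]\equiv V_{10}-3\Lambda$.

It remains to show that $H^i(K)$ has only trivial constituents for $i\neq4$. By Artin's vanishing theorem, $H^i_c(\cV_t,P\otimes\cL)=0$ for $i<4$, and $H^i(\cV_t,P\otimes\cL)=0$ for $i>4$. Let $j:\cV_t\to\PP^4$ be the inclusion. For $i>4$, the stalk $H^i(K)_t$ is then a quotient of $H^{i-1}(\PP^4\setminus\cV_t,Rj_*(P\otimes\cL))$. We stratify $\PP^4\setminus\cV_t$ by the multiplicities of $F$ at the points of $A$, and show that each stratum contributes only trivial constituents.

(a) \emph{Some $a\in A$ has odd multiplicity $m$.} Near such a divisor, rotate the $m$ points close to $a$ once around $a$. This acts by $\pm1$ on $H^1(E_f)$, hence trivially on $P$. It acts by $(-1)^m=-1$ on $\cL$. So the stalk of $Rj_*(P\otimes\cL)$ vanishes.

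(b) \emph{The divisor $4a$.} Use the coordinate $x-a$, or $1/x$ if $a=\infty$. Near this divisor $P$ is independent of $t$, by equivariance. So is $\cL$, because the factors of the resultant coming from the other points of $A$ have canonical square roots there. The stalk is constant in $t$.

(c) \emph{The stratum $2a+\Sym^2(\PP^1\setminus A)$, or a divisor $2a+2b$ with $b\in A$.} A nearby divisor splits as $F_1+G$, with $F_1$ close to $2a$. The cycle of $E_f$ around $F_1$ is well defined up to sign. So $\cH_{10}$ is there a successive extension of trivial local systems. Now $P[4]$ is a perverse quotient of the extension by zero of $\cH_{10}[4]$. Its composition factors are therefore shifts of constant sheaves on the four loci obtained by requiring, or not, that $F_1$ or $G$ be a double point. Also $\cL$ is the external product of a local system in $F_1$, independent of $t$, and of the analogue $\cL'$ of $\cL$ in $G$. By the K\"unneth formula, the divisor $2a+2b$ contributes constant spaces. The other stratum contributes constant spaces tensored with $H^*_c(\PP^1\setminus A,\Q)$ or with $H^*_c(\Sym^2(\PP^1\setminus A),\cL')$. The first has trivial constituents. The second is $\bigwedge^2H^1$ of the Legendre curve, which is trivial.
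\end{proof}

\subsection{Good reduction at $2$}
Let $k$ be the henselisation of $\Q_2(t)$ for the Gauss valuation, and let $I$ be the inertia group of $k\Qb_2$. It is a pro-$2$ group, because the value group of $k\Qb_2$ is divisible. So for odd $\ell$ it acts on every $\ell$-adic local system on $X_{\Qb_2}$ through a finite $2$-group. Fix $g\in I$. For a virtual local system $V$ put
\[
\tau_\ell(V)=\tr(g\mid V_\ell)-\mathrm{rank}\,V .
\]
This depends only on $V$ modulo $\equiv$. For an actual local system it vanishes if and only if $g$ acts trivially.

We use the following theorem (\cite[Prop.~4.2]{Vi}; see also \cite{LZ}). Let $Z$ be a variety over a henselian discretely valued field with arbitrary residue field, and let $g$ lie in the inertia group. Then $\sum_i(-1)^i\tr(g\mid H^i_c(\overline Z,\Q_\ell))$ is an integer independent of the prime $\ell$, provided $\ell$ differs from the residue characteristic.

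The classes $V_k$ and $\Lambda$ are integral combinations of such alternating sums. Indeed $\cH_k$ is a polynomial in $H^1(E_f)$, so one may use fibre powers of the curves $E_f$ and the double cover defining $\cL$. Hence $\tau_\ell(V_{10}-3\Lambda)$ is independent of the odd prime $\ell$.

Take $\ell=3$. As $g$ acts with order prime to $3$, its trace on $V_k$ is the Brauer trace on the cohomology with coefficients reduced modulo $3$. This Brauer trace is additive in the coefficient sheaf. In the Grothendieck group of $\F_3[\mathrm{SL}_2(\F_3)]$-modules,
\[
[\Sym^{10}]=3\,[\Sym^2]+2\,[1].
\]
Indeed both sides have Brauer character $11$ at $\pm1$, and $-1$ at the elements of order $4$. So by Lemma \ref{sums},
\[
\tau_3(V_{10})=3\tau_3(V_2)+2\tau_3(V_0)=3\tau_3(\Lambda).
\]
By Proposition \ref{IC}, $\tau_\ell(H^4(K))=0$ for every odd $\ell$. Thus $I$ acts trivially on $H^4(K)_\ell$, and so on $W_\ell$.

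Consider a finite cover of $X_{\Qb_2}$ cut out by $W_\ell$. It is defined over a finite extension $k_1$ of $\Q_2$, and after enlarging $k_1$ it is unramified at the Gauss valuation. By purity of the branch locus, it extends to a finite \'etale cover of $X$ over $\cO_{k_1}$. By Abhyankar's lemma this extension is tame along $0,1,\infty$ \cite[X, XIII]{SGA1}. Since $W_\ell$ is defined over $\Q$, the choice of embedding of $\Qb$ does not matter. So $W_\ell$ has good reduction at $2$.

\subsection{The monodromy of $W$}\label{mono}
The following proposition completes the proof of Theorem C.

\begin{prop}\label{infinite}
The local monodromies of $W$ are unipotent, and its monodromy group is infinite.
\end{prop}

\begin{proof}
The local monodromies are quasi-unipotent. For each prime $q$, the pro-$q$ part of the inertia group of a cusp dies under specialisation at $q$. So the order of an eigenvalue is prime to every $q$. This proves the first assertion. It also shows that the monodromy group is either trivial or infinite.

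Let $\cZ^\circ_t$ be the $14$-dimensional variety of tuples $(f,w,e_1,\dots,e_{10})$, where $f\in\cU_t$, $w^2=f(0)f(1)f(t)$ and $e_i\in E_f$. Make $E_f$ an elliptic curve by one of its points at infinity. As in \cite{Sc}, the group $\{\pm1\}\times(\{\pm1\}\wr\mathfrak S_{10})$ acts on $\cZ^\circ_t$. One of its characters cuts out $H^4(\cU_t,\cH_{10}\otimes\cL)$ in $H^{14}(\cZ^\circ_t)$, with or without supports. So $W$ is a polarisable variation of Hodge structure of weight $14$.

Write $f=x^4+f_1x^3+f_2x^2+f_3x+f_4$, and let $J(f)=12f_4-3f_1f_3+f_2^2$ be its quadratic invariant. The holomorphic form
\[
\omega_t=\frac{J(f)}{w}\;df_1\wedge\dots\wedge df_4\wedge\frac{dx_1}{y_1}\wedge\dots\wedge\frac{dx_{10}}{y_{10}}
\]
transforms by the character above. Let $\mathrm{vol}(f)$ be the area of $E_f$ for $dx/y$. Up to a constant, $|J(f)|^2\,|\mathrm{disc}f|\,\mathrm{vol}(f)^{10}$ equals $|E_4(\tau)|^2\,|\Delta(\tau)|\,(\mathrm{Im}\,\tau)^{10}$, where $\tau$ is the period of $E_f$. This function is bounded. In terms of the roots $b_1,\dots,b_4$ of $f$, the measure $|df_1\cdots df_4|^2$ is $|\mathrm{disc}f|\,|db_1\cdots db_4|^2$. The $L^2$ norm of $\omega_t$ therefore satisfies
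\begin{equation}\label{norm}
\|\omega_t\|^2\leq C\left(\int_\C\frac{|db|^2}{|b(b-1)(b-t)|}\right)^4 .
\end{equation}
The integral is finite. It grows logarithmically as $t\to0$ or $1$, and it tends to $0$ as $t\to\infty$.

Being square integrable, $\omega_t$ extends holomorphically to a smooth compactification of $\cZ_t^\circ$ with normal crossings boundary. Its class vanishes on the boundary components and is non-zero on $\cZ_t^\circ$. So it defines a non-zero vector of $\Fil^{14}W_t$, of Hodge norm $\|\omega_t\|$. It depends holomorphically on $t$ outside a finite set.

Suppose that the monodromy is trivial. Then the variation is constant, by the theorem of the fixed part \cite[4.1]{De}. So $\omega$ is a holomorphic function with values in a fixed hermitian space. By \eqref{norm} it extends to $\PP^1$ and vanishes at $\infty$. Hence $\omega=0$, a contradiction.
\end{proof}

\section{Zeros of a Hasse invariant}

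This chapter proves Theorem D. We use only that $W$ is of geometric origin over $\Q$, together with Theorem C and Proposition \ref{infinite}.

\subsection{An auxiliary motive}
Over a dense open set $U\subset X_\Q$, choose an equivariant smooth projective compactification $\cZ$ of $\cZ^\circ$ with normal crossings boundary. By \cite{De}, the image of $H^{14}_c(\cZ^\circ_t)$ in $H^{14}(\cZ_t)$ is the kernel of restriction to the boundary components. The kernel of $H^{14}(\cZ_t)\to H^{14}(\cZ_t^\circ)$ is the image of the Gysin maps. So $W$ is a realisation of a motive over $\Q(t)$ in the sense of Andr\'e \cite{An2}. We use three properties of these motives.

\begin{itemize}
\item[(a)] They form a semisimple Tannakian category. Each is a direct summand of a sum of Tate twists of the cohomology of smooth projective varieties.
\item[(b)] Morphisms are built from algebraic correspondences and inverses of Lefschetz isomorphisms. So a given morphism spreads out. For all large $p$ it commutes with the crystalline Frobenius $\varphi$ and with the crystalline comparison isomorphism \cite{Fa}.
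\item[(c)] The invariants of geometric monodromy in a motive $M$ form a submotive, which comes from a motive $M^{\rm fix}$ over $\Q$. Indeed they are the image of the cohomology of a compactified total space \cite[4.1]{De}.
\end{itemize}

We shall shrink $U$ and discard primes finitely many times. All auxiliary objects are chosen independently of $p$.

\begin{lemma}\label{motive}
There are a motive $M$ in the tensor category generated by $W$, and an integer $a>0$, with the following properties.
\begin{itemize}
\item[(i)] $M_\dR=\Fil^{-a}M_\dR$, and $\gr^{-a}M_\dR$ has rank one.
\item[(ii)] Exactly one isotypic component $\cN$ of the connection $M_\dR\otimes\C$ maps non-trivially to $\gr^{-a}$. It is irreducible of rank $m>1$, and is defined over $\Q$.
\item[(iii)] For all large $p$, the projector onto $\cN$ commutes with $\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of the monodromy group of $W$. It is connected, being generated by unipotent elements, and it is semisimple \cite[4.2]{De}. Let $\cA\subset\End(W)$ be the commutant of $\End(W)^{\rm fix}$. This is a submotive, and its fibre is the linear span of $\mathbf G$.

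At a Hodge generic point, the Hodge cocharacter normalises $\mathbf G$ \cite[Theorem 1]{An1}. So it acts on $\cA$ through a cocharacter $\nu$ of $\mathbf G^{\rm ad}$. If $\nu$ were trivial, the monodromy group would preserve both the Hodge metric and a lattice, and would be finite. So $\nu$ is non-trivial. The largest Hodge index of $\cA$ is then positive. Let $h$ be its multiplicity and put $M=\bigwedge^h\cA$. The extreme Hodge indices $\pm a$ of $M$ are non-zero and have multiplicity one. This gives (i).

The Hodge grading of $M$ is given by $\nu$. So the weight $-a$ occurs in exactly one irreducible $\mathbf G$-constituent of $M$, and this constituent has multiplicity one. It is non-trivial, hence of dimension $>1$. By uniqueness, the corresponding subconnection is defined over $\Q$. This gives (ii).

Let $Z$ be the centre of $\End(M)^{\rm fix}$, a motive over $\Q$. The algebra $Z_p\otimes\Qb_p$ is a product of copies of $\Qb_p$, indexed by the classes of irreducible geometric constituents of $M_p\otimes\Qb_p$. The group $\Gal(\Qb/\Q)$ acts by permuting these classes. For $q\neq p$, the constituents have good reduction at $q$. Inertia at $q$ has trivial outer action on the tame fundamental group of $X_{\Fb_q}$, so it fixes them. For large $p$, the representation $Z_p$ is crystalline at $p$ and has finite image, so it is unramified at $p$ too. By Minkowski's theorem, the Galois action on $Z_p$ is trivial. Hence $\varphi=1$ on $Z_\dR\otimes\Q_p$. The projector onto $\cN$ lies in $Z_\dR$, which gives (iii).
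\end{proof}

\subsection{The Hasse invariant}
Let $p$ be large. On the $p$-adic completion of a model of $U$, take the Frobenius lift $\sigma(t)=t^p$. By Mazur's theorem (\cite{Ma}, \cite[Theorem 8.26]{BO}, \cite[Theorem 6.2]{Fa}), the horizontal $\sigma$-linear operator $\Phi=p^a\varphi$ preserves the integral de Rham realisation of $M$. Modulo $p$ it kills $\Fil^{1-a}$, and it maps $\sigma^*\gr^{-a}$ isomorphically onto a line subbundle $L$. This subbundle is stable under the connection. By Lemma \ref{motive} it lies in $\cN$ modulo $p$. The \emph{Hasse invariant} is the projection
\[
\eta:L\longrightarrow\gr^{-a}.
\]

\begin{prop}\label{hasse}
There is a constant $c$ such that, for all large $p$, the map $\eta$ is non-zero and has a zero of order at most $c$ at some point of $U(\Fb_p)$.
\end{prop}

\begin{proof}
Let $\overline\cN$ be Deligne's extension of $\cN$ to $\PP^1_\Q$. It has logarithmic poles with nilpotent residues at $0,1,\infty$. Let $\cQ$ be the quotient line bundle of $\overline\cN$ extending $\gr^{-a}$. Its dual is the canonical extension of the top Hodge bundle of $M^\vee$. That bundle has non-negative degree, and the degree is zero only if it is horizontal \cite{Pe}. Since $\cN$ is irreducible of rank $>1$, we get $\deg\cQ=-d$ with $d>0$.

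Let $e^*$ be a local generator of $\cQ^\vee\subset\overline\cN^\vee$, and let $\partial$ be a local generator of the logarithmic tangent bundle. The Wronskian
\[
e^*\wedge\nabla_\partial e^*\wedge\dots\wedge\nabla_\partial^{m-1}e^*
\]
defines a global section of a line bundle on $\PP^1_\Q$. It is non-zero because $\cN$ is irreducible. Let $w$ be the degree of this line bundle. For large $p$ all these data reduce modulo $p$, and the Wronskian stays non-zero.

Extend $L$ to a line subbundle of $\overline\cN$ over $\PP^1_{\Fb_p}$. It is stable under the logarithmic connection, and its residues are nilpotent, hence zero. So $L$ carries a connection without poles, and $p$ divides $\deg L$. The map $\eta$ extends to $L\to\cQ$.

Let $s$ generate $L$ near a point, and suppose that $\eta=\langle e^*,s\rangle$ vanishes there to order at least $k$. As $\nabla_\partial s$ is a multiple of $s$, the function $\langle\nabla_\partial^ie^*,s\rangle$ vanishes to order at least $k-i$. By Cramer's rule, the product of $s$ and the Wronskian vanishes to order at least $k-m+1$. Hence $k\leq c$, where $c=w+m-1$.

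In particular $\eta\neq0$. Its number of zeros on $\PP^1$, counted with multiplicity, is $-d-\deg L$. This is non-negative and congruent to $-d$ modulo $p$, so it is at least $p-d$. There are thus at least $(p-d)/c$ distinct zeros. For large $p$, one of them lies in $U$.
\end{proof}

\subsection{Proof of Theorem D}
Take $p>c+1$ large, and let $\bar x\in U(\Fb_p)$ be a zero of $\eta$. Let $e$ be a section of $\cN$ generating $\gr^{-a}$ near $\bar x$, and let $s$ be $\Phi(e)$ modulo $p$. Then $s\equiv\eta e$ modulo $\Fil^{1-a}$, where $\eta$ is now a rational function. It follows that $\Phi(s)=\eta^ps$.

Let $\kappa$ be the perfect closure of $\Fb_p(t)$, and let $\mathcal K$ be the fraction field of its ring of Witt vectors. Map $t$ to its Teichm\"uller lift in $\mathcal K$. This is compatible with $\sigma$ and induces the Gauss valuation. The restriction of $M_p$ to the Galois group of $\mathcal K$ is crystalline, with filtered $\varphi$-module $M_\dR\otimes\mathcal K$.

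Since $\eta\neq0$, the part of this module on which $\Phi$ has slope $0$ has rank one. Over the Witt vectors of $\overline\kappa$ it has a generator $u$ fixed by $\Phi$. Modulo $p$ we have $u\equiv\lambda s$, with
\[
\lambda^{p-1}=\eta^{-p}.
\]
Now $\varphi(u)=p^{-a}u$ and $u\in\Fil^{-a}$. So $u$ defines a Galois-stable line in $M_p$. The Galois group acts on this line by $\psi\chi_{\rm cyc}^{a}$, where $\psi$ is unramified and reduces modulo $p$ to the Kummer character $\bar\psi$ of $\lambda$. The order of $\eta$ at $\bar x$ lies between $1$ and $c<p-1$. So $\bar\psi$, viewed as a character of the Galois group of $\Fb_p(t)$, is ramified at $\bar x$.

Let $Y\to X_{\Qb}$ be the connected Galois cover in the statement, with group $\Gamma$. The kernel of $\pi_1(X_{\Qb})\to\Gamma$ acts on $W_p$, hence on $M_p$, through a pro-$p$ group. So the restriction of $\bar\psi$ to the Galois group of $\mathcal K\Qb_p$ factors through the image of that group in $\Gamma$. This image stabilises a point $y$ of $Y$ above the Gauss point. As $\bar\psi$ has order prime to $p$, it factors through the action on the residual curve of $y$. By \S\ref{conv}, the stabiliser of a branch at $y$ above $\bar x$ is therefore not a $p$-group.

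This stabiliser preserves a component of $Y$ above the open residue disc of $\bar x$. The open disc is an increasing union of interior discs, and its monodromy group is the union of theirs. So one of them is not a $p$-group. \qed

\section{The decomposition group at $p$}

\begin{theorem}\label{main}
For every sufficiently large prime $p$, the natural maps
\[
\Gal(\Qb_p/\Q_p)\longrightarrow G_{\{p\}}
\]
are injective.
\end{theorem}

\begin{proof}
Choose a lattice in $W_p$ stable under $\pi_1(X_\Q)$. Let $Y\to X_{\Qb}$ be the connected Galois cover trivialising its reduction modulo $p$. By Theorems B and D, it suffices to show that $Y$ has a finite \'etale model over $X$ over $\Z[1/p,\mu_p]$.

Put $F=\Q(\mu_p)$, and take the base point $b=\zeta_p\in X(\cO_F[1/p])$. The subgroup $\pi_1(Y)$ is normal in $\pi_1(X_F,b)$. Its product with the image of the section $\Gal(\Qb/F)\to\pi_1(X_F,b)$ defines a model $Y_F$ of $Y$, with a rational point above $b$. A geometrically connected pointed cover has no automorphisms, so such a pointed model is unique over any extension of $F$.

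Let $\cO$ be the strict henselisation of $\cO_F$ at a prime above $q\neq p$. By Theorem C, $Y$ is the geometric generic fibre of the lift to $X_\cO$ of a tame cover of $X_{\Fb_q}$. This lift is finite \'etale, and its fibre above $b$ is split because $\cO$ is strictly henselian. By uniqueness, its generic fibre is the base change of $Y_F$. So the normalisation of $X_{\cO_F[1/p]}$ in $Y_F$ is finite \'etale.
\end{proof}

\begin{corollary}
Let $p$ be sufficiently large.
\begin{itemize}
\item[(i)] Every finite extension of $\Q_p$ is a completion of a number field unramified outside $p$ and $\infty$. In particular every integer divides the order of $G_{\{p\}}$.
\item[(ii)] Let $K$ be a number field, and let $S$ be a set of places of $K$ containing those above $p$ and $\infty$. For every $v\mid p$, the map $\Gal(\overline K_v/K_v)\to\Gal(K_S/K)$ is injective.
\end{itemize}
\end{corollary}

\begin{proof}
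By the theorem, a finite extension $k$ of $\Q_p$ lies in a completion $F_v$ of a finite Galois extension $F\subset\Q_{\{p\}}$. The subfield of $F$ fixed by $\Gal(F_v/k)$ has completion $k$. This proves (i). For (ii), note that $K_S$ contains $\Q_{\{p\}}$.
\end{proof}

\begin{remark}
(i) The proof of Theorem B works unchanged for any set $S$ containing $p$, with covers defined over $\Z[1/S,\mu_p]$. The $p$-torsion of the Legendre family then gives the case $S=\{2,p\}$ of \cite[Th\'eor\`eme A]{CC} at any odd prime $p$, without automorphic forms.

(ii) Theorem B holds for every odd prime, so each remaining odd case would follow from a single suitable cover. The system $W$ cannot serve for all of them. For example, the identity modulo $3$ used in Chapter 2 shows that the geometric monodromy of $W_3$ is a pro-$3$ group.
\end{remark}

\end{document}
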